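\documentclass[11pt]{amsart}

\usepackage[english]{babel}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\title{Invariant random Schottky groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\sub}{\mathrm{Sub}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bs}{\backslash}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\calA}{\mathcal A}
\newcommand{\calO}{\mathcal O}
\newcommand{\calW}{\mathcal W}

\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{question}{Question}

\begin{document}

\begin{abstract}
  In Lie groups of rank one and in acylindrically hyperbolic groups, we construct ergodic invariant random subgroups which are freely generated by conjugates of prescribed elements. The only condition on these elements is a lower bound on their translation length. It follows that every simple Lie group of rank one, including $\SU(n,1)$ and $\Sp(n,1)$, has discrete ergodic invariant random subgroups which are not induced from a lattice. This answers a question of Ab\'ert, Bergeron, Biringer, Gelander, Nikolov, Raimbault and Samet. It also follows that every countable acylindrically hyperbolic group has a weakly mixing invariant random subgroup which is faithful and spanning in the sense of Glasner and Hase.
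\end{abstract}

\maketitle

Let $G$ be a locally compact second countable group. An {\em invariant random subgroup} (IRS) of $G$ is a random closed subgroup whose law does not change under conjugation \cite{AGV,7s}. In simple Lie groups of higher rank, the Stuck--Zimmer theorem \cite{SZ} says that the only interesting ergodic examples are random conjugates of lattices. In negative curvature there are many more, but the known constructions need some structure to start from. Some take place inside a lattice or a normal subgroup \cite{BGK,GH}. Others assemble random spaces from pieces glued along points or hypersurfaces \cite{Bowen,7s2,Raimbault}, and these have no known analogue in complex hyperbolic space or in a general hyperbolic group.

We give a construction which relies only on hyperbolicity and unimodularity. It produces random Schottky groups of infinite rank whose generators lie in conjugacy classes chosen in advance. We state its two main consequences first.

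\subsection*{Lie groups of rank one}

An IRS of a lattice $\Gamma < G$ {\em induces} an IRS of $G$, obtained by conjugating it by a random element of $G/\Gamma$. The authors of \cite{7s2} built ergodic IRSs of $\SO(n,1)$ which do not arise in this way, and they ask in their introduction whether there are any in $\SU(n,1)$. To our knowledge none was known in $\SU(n,1)$ or $\Sp(n,1)$ for $n \ge 2$, nor in $F_4^{-20}$. For the last two families, property (T) and the arithmeticity of lattices might suggest that none exists.

\begin{theo} \label{lie}
  Let $G$ be a connected simple Lie group of real rank one with finite centre. There are continuum many ergodic IRSs $H$ of $G$ such that almost surely $H$ is discrete and free, and no finite-index subgroup of $H$ is contained in a lattice.

  If $G$ is locally isomorphic to $\Sp(n,1)$, $n \ge 2$, or to $F_4^{-20}$, they can be chosen so that almost surely $H$ is not a Chabauty limit of subgroups of lattices.
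\end{theo}

The IRSs in the second part are thus not even weak limits of convex combinations of induced IRSs. In particular they are not co-sofic. Non-co-sofic IRSs were recently found in all groups of rank one by Gelander \cite{Gelander}, by induction from lattices with non-sofic quotients.

Our construction gives no upper bound on the injectivity radius of the quotient manifolds, so some rigidity may remain.

\begin{question}
  Is an ergodic IRS of $\Sp(n,1)$, $n\ge 2$, induced from a lattice if it is discrete and its quotients have injectivity radius bounded above?
\end{question}

\subsection*{Acylindrically hyperbolic groups}

An IRS $H$ of a countable group $\Gamma$ is {\em faithful} if no nontrivial element lies in $H$ almost surely. It is {\em spanning} if the elements which lie in $H$ with positive probability generate $\Gamma$. Glasner and Hase \cite{GH} raised the problem of finding ergodic IRSs with both properties, and proved that acylindrically hyperbolic groups have nontrivial weakly mixing IRSs with the first. Examples with both were known in free and surface groups. Raimbault \cite{Raimbault} gave examples in the reflection groups of compact right-angled hyperbolic polyhedra, and proposed hyperbolic right-angled Coxeter groups as the next case. See also \cite{Winters} for IRSs in acylindrically hyperbolic groups which surject onto $\ZZ$.

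\begin{theo} \label{discrete}
  Every countable acylindrically hyperbolic group $\Gamma$ has a weakly mixing IRS $H$ which is faithful, spanning and almost surely free.

  If $\Gamma$ is a non-elementary hyperbolic group, we can also arrange that almost surely $H$ has a basis which meets all but finitely many conjugacy classes of $\Gamma$.
\end{theo}

\subsection*{Prescribing a basis}

For an isometry $g$ of a metric space, let $\tau(g) = \lim d(x,g^nx)/n$ be its translation length. We call an action on a Gromov-hyperbolic space {\em non-elementary} if there are two loxodromic elements with no common fixed point at infinity. Both theorems above come from the following one.

\begin{theo} \label{main}
  Let $G$ be a unimodular locally compact second countable group with a continuous, cobounded, non-elementary isometric action on a geodesic hyperbolic space $X$. Assume either that $X$ and the action are proper, or that $G$ is countable and the action is acylindrical. Then for all large enough $\ell$ the following holds.

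  For every non-empty countable set $W \subset \{w \in G : \tau(w) \ge \ell\}$ there is an ergodic IRS $H$ of $G$ such that almost surely:
  \begin{enumerate}
  \item $\tau(h) \ge \ell/2$ for all $h \in H \setminus\{1\}$, and in particular $H$ is discrete;
  \item $H$ is free, with a basis which consists of conjugates of elements of $W$ and contains infinitely many conjugates of each of them.
  \end{enumerate}
\end{theo}

We grow $H$ from a base point, adding random generators whose axes meet an expanding quasiconvex set. To keep the group free and discrete, we must forbid two axes to travel together for long. The difficulty is to do this in such a way that the final law does not depend on the base point. Shearer's point process is well suited to this, as it enforces exclusion and is given by a formula which refers to no ordering. However, it requires each object to exclude only a small mass of others, whereas an axis is infinite and excludes an infinite mass.

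The main new idea is to replace each axis by a signed sum of compact arcs: those covering two periods, minus those covering one period. A bounded convex set which meets the axis meets exactly one more arc of the first kind than of the second, so the sum counts the axis once. The exclusion between compact arcs is weak enough for a cluster expansion to converge.

The other ingredients are borrowed. The geometric induction is a version of the windmills of Dahmani, Guirardel and Osin \cite{DGO}. The point process is due to Shearer \cite{Shearer}; see \cite{SS} for its relation with partition functions and \cite{HT} for a continuous version. Building a unimodular random space by an exploration whose order does not matter is familiar from random planar maps, as in \cite{Curien}.

\subsection*{Organisation}

Section \ref{sec:geom} contains the geometry and Section \ref{sec:hardcore} the probability; they are independent of each other. We combine them in Section \ref{sec:random} to prove Theorem \ref{main}. Theorems \ref{lie} and \ref{discrete} are deduced in Sections \ref{sec:lie} and \ref{sec:discrete}.


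\section{Rotating families} \label{sec:geom}

\subsection{Nomenclature}

Let $G$, $X$, $W$ be as in Theorem \ref{main}, with $X$ being $\delta$-hyperbolic. We write $A^r$ for the open $r$-neighbourhood of $A \subset X$, and $O(1)$ for a quantity bounded in terms of $\delta$ alone. A point or set is {\em close to} $A$ if it lies in $A^{O(1)}$. A set $A$ is $Q$-quasiconvex if all geodesics with ends in $A$ lie in $A^Q$.

We refer to \cite{CDP} for hyperbolic spaces. We use the thinness of geodesic polygons, the inequality $(x|z)_o \ge \min((x|y)_o,(y|z)_o) - \delta$ for Gromov products, and the following consequence of approximation by trees.
\begin{itemize}
\item[(H)] Let $\gamma$ be a unit speed geodesic from $x$ to $y$ and let $\pi(z) = (z|y)_x$. Then $\gamma([0,\pi(z)])$ is close to $[x,z]$. If $\pi(z')-\pi(z)$ exceeds a constant $O(1)$ then $\gamma([\pi(z),\pi(z')])$ is close to $[z,z']$.
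\end{itemize}

We will need constants
\[
Q \ll \eta \ll \theta \ll \rho \ll c \ll D \ll B \ll \ell .
\]
The first two depend only on $\delta$: the value of $Q$ comes from the proof of Proposition \ref{pingpong}, and $\eta$ exceeds all the constants implied below by the word ``close''. Each of the others is large in terms of the preceding ones and of the action. None depends on $W$.

For $w \in W$ choose a point $o_w$ where the displacement $\ell_w = d(o_w,wo_w)$ is within $1$ of its infimum. Let $A_w : \RR \to X$ be the unit speed path with $A_w(0)=o_w$ obtained by concatenating the geodesics $w^n[o_w,wo_w]$. Its subpaths of length $\ell_w \ge \ell$ are $(1,1)$-quasigeodesics. By the local-to-global principle, $A_w$ is a quasigeodesic with constants depending only on $\delta$. Hence each compact subpath is at Hausdorff distance $O(1)$ from a geodesic with the same ends.

A {\em site} of type $w$ is a coset $v = x\langle w\rangle$, labelled by $w$. It has a generator $g_v = xwx^{-1}$ and an axis $xA_w$, whose parametrisation is defined up to a shift in $\ell_w\ZZ$. We denote the axis by $v$ as well. The group $G$ acts on sites, with $g_{hv} = hg_vh^{-1}$ and $g_vv = v$. For a set $\omega$ of sites, $\langle\omega\rangle$ is the group generated by the $g_v$, $v \in \omega$, and $|\omega| \subset X$ is the union of their axes.

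An {\em arc} of a site is the restriction of its axis to a closed interval, possibly all of $\RR$. Two arcs $\alpha,\beta$ {\em conflict}, written $\alpha\sim\beta$, if
\[
\diam(\alpha^\eta \cap \beta^\eta) > \theta .
\]
An arc conflicts with a set of sites if it conflicts with one of them. A {\em configuration} is a set $\omega$ of sites which is invariant under $\langle\omega\rangle$ and in which no two distinct sites conflict. In the language of \cite{DGO} it is a rotating family with a small cancellation condition. Our IRS will be $\langle\omega\rangle$ for a random configuration $\omega$.

\subsection{Windmills}

Let $Y$ be a non-empty $Q$-quasiconvex set and $C = Y^\rho$. Since $\rho \ge Q$, the set $C$ is quasiconvex with a constant which depends on $\delta$ but not on $Q$. For a site $v$ meeting $C$, let $I_v$ be the smallest closed interval containing $\{t : v(t) \in C\}$, and let $J_v$ be the closed $c$-neighbourhood of $I_v$ in $\RR$.

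\begin{lem} \label{local}
  With this notation the following hold.
  \begin{enumerate}
  \item \label{absorb} For every $r$ there is $r'>0$, depending only on $r$ and $\delta$, with the following property. If both ends of an arc lie in $Y^r$, then what remains after removing a length $r'$ at each end is close to $Y$, hence contained in $C$.
  \item \label{escape} If $t \in I_v$ is at distance at least $c$ from the ends of $I_v$ then $v(t) \in C$. Moreover $d(v(t),C) \to \infty$ as $d(t,I_v) \to \infty$, at a rate depending only on $\delta$ and $\rho$.
  \item \label{trace} If $\alpha$ is an arc of $v$ and $\beta$ is any arc, both meeting $C$, then $\alpha\sim\beta$ if and only if $\alpha|_{J_v} \sim \beta$.
  \end{enumerate}
\end{lem}

\begin{proof}
  Let the ends $p,q$ of an arc be within $r$ of $p',q' \in Y$. Each point of the arc is close to one of $[p,p']$, $[p',q']$, $[q',q]$, and far from the ends only the second is possible. This proves \eqref{absorb}, and the first half of \eqref{escape} follows. For the second half, suppose that $v(t) \in C^r$ with $t > t_1 = \max I_v$. No parameter greater than $t_1$ is mapped into $C$, so \eqref{absorb} applied to $v|_{[t_1,t]}$ bounds $t - t_1$ in terms of $r+\rho$ and $\delta$. The other end of $I_v$ is treated in the same way.

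  For \eqref{trace}, there is nothing to prove unless $\alpha$ has a parameter $t \notin J_v$ with $d(v(t),b') < 2\eta$ for some $b' \in \beta$. Say $t > t_1 + c$. Since $\alpha$ meets $C$ it contains $v|_{[t_1,t]}$. Pick $b \in \beta\cap C$ and consider the points $v(u)$ for $t_1 + c/3 \le u \le t_1 + 2c/3$. Each is close to one of $[v(t_1),b]$, $[b,b']$, $[b',v(t)]$. The first is close to $C$, so it is excluded by \eqref{escape}. The last is excluded because $c \gg \eta$. So these points are close to $\beta$, and they form a subset of $\beta^\eta$ of diameter greater than $\theta$.
\end{proof}

A {\em windmill} is a triple $(\omega,E,C)$ with the following properties, where $\omega$ is a configuration and $K = \langle\omega\rangle$.
\begin{itemize}
\item[(W1)] $E$ is a $K$-invariant open set, and $C = Y^\rho$ for some non-empty $K$-invariant $Q$-quasiconvex set $Y$ containing $E \cup |\omega|$.
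\item[(W2)] Every arc of length at least $D$ with both ends in $C$ meets $E$ or conflicts with $\omega$.
\item[(W3)] $\tau(k) \ge \ell/2$ for all $k \in K\setminus\{1\}$.
\end{itemize}
One should think of $E$ as the region already explored, of $\omega$ as what was found there, and of $C$ as the region to be explored next.

An arc is {\em fresh} if it meets $C$, misses $E$ and does not conflict with $\omega$. For a fresh site $v$ the interval $I_v$ has length at most $D$, by (W2). We also have
\begin{equation} \label{noself}
  v \not\sim kv \quad\text{for every fresh site $v$ and every } k \in K\setminus\{1\}.
\end{equation}
Indeed, if $v\sim kv$ then two applications of Lemma \ref{local}\eqref{trace} give $v|_{J_v} \sim k(v|_{J_v})$. So $k$ moves some point by at most $D+2c+2\eta$, contrary to (W3).

A set of fresh sites is {\em admissible} if it is $K$-invariant and no two distinct members conflict.

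\begin{prop} \label{pingpong}
  Let $(\omega,E,C)$ be a windmill with group $K$ and let $\xi$ be admissible. Put
  \[
  F = \langle\xi\rangle,\quad \omega' = F(\omega\cup\xi),\quad E' = FC,\quad Y' = E'\cup|\omega'|,\quad C' = (Y')^\rho .
  \]
  \begin{enumerate}
  \item \label{next} The triple $(\omega',E',C')$ is a windmill with group $K' = F\rtimes K$. This group is the free product of $K$ and the free group on the $g_v$, where $v$ runs over representatives of $K\bs\xi$.
  \item \label{meet} The sites of $\omega'$ which meet $C$ are those of $\omega\cup\xi$.
  \item \label{apart} Let $\calA$ be the set of arcs which meet $C$ and do not conflict with $\omega\cup\xi$. An arc in $\calA$ does not conflict with $\omega'$. For $g \in F\setminus\{1\}$ it misses $gC$ and conflicts with no arc in $g\calA$.
  \end{enumerate}
\end{prop}

\begin{proof}
  {\em Half-spaces.} Choose $x_v \in v\cap C$ for each $v\in\xi$. A {\em letter} is a symbol $s = g_v^{\pm1}$ with $v \in \xi$, and we then write $v_s = v$ and $x_s = x_v$. Let $\gamma_s$ be a geodesic from $x_s$ to $sx_s$. It is close to $v_s$ and has length $\ell_s\ge\ell$. The function $\pi_s(z) = (z|sx_s)_{x_s}$ is $1$-Lipschitz, and a direct computation gives
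  \begin{equation} \label{flip}
    \pi_s(sz) = \ell_s - \pi_{s^{-1}}(z).
  \end{equation}

  For $z \in C$ the point $\gamma_s(\pi_s(z))$ is close to $[x_s,z]$, hence to $C$. As $I_{v_s}$ has length at most $D$, Lemma \ref{local}\eqref{escape} gives a constant $B_0 = B_0(\delta,\rho,D)$ such that $\pi_s \le B_0$ on $C$. Let $B_1 = B_0 + 2\theta$. By (H), if an arc meets both $C$ and $\{\pi_s \ge B_1\}$ then $\gamma_s([B_0,B_1])$ is close to it. Therefore
  \begin{equation} \label{block}
    \text{an arc which meets $C$ and $\{\pi_s\ge B_1\}$ conflicts with $v_s$.}
  \end{equation}

  Let $U_s = \{\pi_s \ge B\}$ and $U_s^+ = \{\pi_s > \ell_s - B\}$. Then $U_s^+$ is at distance at least $\ell - 2B \ge \ell/2$ from $X \setminus U_s$. We claim that the $U_s$ are pairwise disjoint. Suppose that $z \in U_s\cap U_t$ with $s \ne t$. If $t = s^{-1}$ then $(sx_s|s^{-1}x_s)_{x_s} \ge B-\delta$, which is impossible since $x_s$ is close to $[s^{-1}x_s,sx_s]$. So $v_s \ne v_t$. By (H) some point $y \in [x_t,z]$ is close to $\gamma_s(B_0)$. Then $d(y,x_s) \le B_0+O(1)$, and since $x_s \in C$ we get
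  \[
  \min(d(x_t,y),B) - \delta \le \pi_t(y) \le 2B_0+O(1).
  \]
  Thus $d(x_s,x_t) \le 3B_0+O(1)$. It follows that $(z|tx_t)_{x_s}$, and then $\pi_s(tx_t)$, is at least $B - 3B_0 - O(1) \ge B_1$. By \eqref{block} we get $v_t\sim v_s$, a contradiction.

  From the claim and \eqref{flip} we obtain, for every non-empty reduced word $g = s_1\cdots s_n$,
  \begin{equation} \label{pp}
    g\big(X\setminus U_{s_n^{-1}}\big) \subset U_{s_1}^+ .
  \end{equation}

  {\em The group and the configuration.} The set $X_0 = X\setminus\bigcup_s U_s$ contains $C$, and by \eqref{block} it contains every arc in $\calA$. So \eqref{pp} gives $gC\cap C = \emptyset$. Hence $F$ is free on the $g_v$, $v\in\xi$, and $F\cap K = \{1\}$. By \eqref{noself} the group $K$ permutes this basis freely, which gives the description of $K'$. Clearly $\langle\omega'\rangle = K'$, and this group preserves $\omega'$ and $E'$.

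  A site of $\omega'$ outside $\omega\cup\xi$ can be written $gu$, where $u \in \omega\cup\xi$ and $g = s_1\cdots s_n$ is a non-empty reduced word with $v_{s_n} \ne u$. By \eqref{block} the site $u$ misses $U_{s_n^{-1}}$, so $gu \subset U_{s_1}^+$. Thus all these sites, and all the sets $gX_0$ with $g\in F\setminus\{1\}$, lie in $\bigcup_s U_s^+$, which is at distance at least $\ell/2$ from $X_0$. This proves \eqref{meet} and \eqref{apart}. Writing $\widehat C = C\cup|\xi|$, it also shows that
  \begin{equation} \label{rest}
    Y' = F\widehat C \subset \widehat C \cup \bigcup_s U_s^+ .
  \end{equation}

  Two distinct sites of $\omega'$ can be translated to $u'$ and $gu$, with $u,u' \in\omega\cup\xi$ and $g = s_1\cdots s_n$ as short as possible. If $g=1$ they do not conflict. Otherwise $v_{s_n}\ne u$ and $v_{s_1}\ne u'$, so $gu\subset U_{s_1}^+$ while $u'$ misses $U_{s_1}$. Hence $\omega'$ is a configuration.

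  {\em Properties} (W3) {\em and} (W1). Let $g = s_1\cdots s_n$ be reduced, $h_i = s_1\cdots s_i$, $y \in C$ and $z\in gC$. By \eqref{pp} we have $h_{i-1}^{-1}y \notin U_{s_i}$ and $h_{i-1}^{-1}z\in U_{s_i}^+$. So $[y,z]$ spends a length at least $\ell/2$ in each of the sets $h_{i-1}(U_{s_i}\setminus U_{s_i}^+)$. These are disjoint because $h_iU_{s_{i+1}} \subset h_{i-1}U_{s_i}^+$, and so $d(C,gC)\ge n\ell/2$. Now $K'$ acts without inversions on the Cayley tree of $F$, whose vertex set is $K'/K$. An element of $K'$ is thus either conjugate into $K$, or has $m$th power in $gK$ with $g$ of length at least $m$, for every $m \ge 1$. This gives (W3).

  By (H), for $1 \le i\le n$ there is a point $m_i \in [y,z]$ close to the site $h_{i-1}v_{s_i} = h_iv_{s_i}$. Put $m_0=y$ and $m_{n+1}=z$. The subsegments $[m_i,m_{i+1}]$ cover $[y,z]$, and both ends of $[m_i,m_{i+1}]$ are close to $h_i\widehat C$. The set $\widehat C$ is $O(1)$-quasiconvex, as all sites of $\xi$ meet $C$. So every geodesic with ends in $E'$ is close to $Y'$. Conversely every point of $Y'$ is close to such a geodesic. By thinness of polygons $Y'$ is quasiconvex, with a constant which depends on $\delta$ but not on $Q$. We take $Q\ge 1$ to be at least this constant, and (W1) holds.

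  {\em Property} (W2). Suppose that an arc $\alpha$ of length at least $D$ has both ends in $C'$, misses $E'$ and does not conflict with $\omega'$. By Lemma \ref{local}\eqref{absorb} it has a subarc $\alpha_0$ of length $D/2$ which is close to $Y'$. Let $p \in Y'$ be close to a point of $\alpha_0$. After translating by $F$, either $p\in C$, or $p$ lies on some $v\in\xi$ and is at least as near to $x_v$ as to $g_v^{\pm1}x_v$. In both cases $\pi_s(p)\le\ell_s/2$ for all letters $s$, using \eqref{block}. Since $\ell\gg B,D$, it follows from \eqref{rest} that $\alpha_0$ is close to $\widehat C$.

  In particular each end of $\alpha_0$ is close to $C$ or to a site of $\xi$. Hence $\alpha_0$ is covered by $C^\eta$ and at most two sets $u^\eta$ with $u\in\xi$. Its intersection with each $u^\eta$ has diameter at most $\theta$. As $\alpha_0$ misses $C$, Lemma \ref{local}\eqref{absorb} bounds the diameter of $\alpha_0\cap C^\eta$ in terms of $\rho$ and $\delta$. Since $\alpha_0$ is connected, its diameter is bounded in terms of $\delta,\theta,\rho$. This is absurd for large $D$.
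\end{proof}

\subsection{Exploring a configuration} \label{explore}

Let $\omega$ be a configuration and $C \subset X$. If $\zeta$ is the set of sites of $\omega$ which meet $C$, let $\omega[C] = \langle\zeta\rangle\zeta$ be the configuration it generates, and put
\[
\Psi_\omega(C) = \big(\langle\zeta\rangle C\cup|\omega[C]|\big)^\rho .
\]
Both increase with $C$. A {\em seed} is a non-empty set $Y_0\subset X$ of diameter at most $1$. The {\em exploration} of $\omega$ from $Y_0$ is defined by $\omega_0=\emptyset$, $E_0=\emptyset$, $C_0=Y_0^\rho$ and
\[
\omega_{n+1} = \omega[C_n],\qquad E_{n+1} = \langle\omega_{n+1}\rangle C_n,\qquad C_{n+1} = \Psi_\omega(C_n).
\]
Let $\xi_n$ be the set of sites of $\omega\setminus\omega_n$ which meet $C_n$. The $C_n$ exhaust $X$, so $\omega=\bigcup_n\omega_n$. Note that $\omega_n$ determines the exploration up to $(\omega_n,E_n,C_n)$.

\begin{lem} \label{exploration}
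  Each $(\omega_n,E_n,C_n)$ is a windmill, the set $\xi_n$ is admissible for it, and the next windmill is the one given by Proposition \ref{pingpong}. Conversely, every sequence of successive admissible choices starting from $(\emptyset,\emptyset,C_0)$ is the exploration of a unique configuration.
\end{lem}

\begin{proof}
  For $n=0$ condition (W2) is vacuous as $D\gg\rho$. A site of $\xi_n$ does not conflict with $\omega_n$, because $\omega$ is a configuration. It misses $E_n$, since otherwise one of its $\langle\omega_n\rangle$-translates would meet $C_{n-1}$ and it would belong to $\omega_n$. So $\xi_n$ is admissible, and the first assertion follows by induction.

  Conversely, given successive admissible choices, $\omega=\bigcup_n\omega_n$ is a configuration. For $m>n$, a site of $\omega_{m+1}$ which meets $C_n\subset E_m$ lies in $\omega_m$, by Proposition \ref{pingpong}\eqref{meet}. By descending induction, the sites of $\omega$ which meet $C_n$ are those of $\omega_n\cup\xi_n$.
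\end{proof}

By Proposition \ref{pingpong}\eqref{next}, the group $\langle\omega\rangle$ of any configuration is therefore free. It has a basis consisting of one $g_v$ for each $n$ and each $\langle\omega_n\rangle$-orbit in $\xi_n$, and its nontrivial elements satisfy $\tau\ge\ell/2$. The next lemma shows that an exploration never runs out of fresh sites. We fix a Haar measure on $G$.

\begin{lem} \label{room}
  There is $m_0>0$ such that for every windmill $(\omega,E,C)$ occurring in an exploration and every $w\in W$, there is a relatively compact Borel set $\Theta\subset G$ of measure at least $m_0$ such that the sites $x\langle w\rangle$, $x\in\Theta$, are fresh and lie in distinct $\langle\omega\rangle$-orbits.
\end{lem}

\begin{proof}
  Fix $o\in X$ and $R_0$ such that $Go$ is $R_0$-dense. Let $b_1,\dots,b_4$ be powers of four loxodromic elements with disjoint pairs of fixed points. There is $R$, independent of the powers, such that $(b_io|b_jo)_o\le R$ and $(b_i^{-1}o|b_j^{-1}o)_o\le R$ for $i\ne j$. We take the $d(o,b_io)$ large in terms of $R,R_0,\delta$, and we make these choices before that of $\rho$. We claim that if a site $u$ passes within $R_0$ of $o$ and $y\in X$, then for some $i$
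  \begin{equation} \label{turn}
    (y|b_ip)_o\le R+2\delta\quad\text{for all } p\in u .
  \end{equation}
  Cut $u$ into two rays at a point within $R_0$ of $o$. Points $p,p'$ on the same ray satisfy $(p|p')_o\ge\min(d(o,p),d(o,p'))-R_1$, with $R_1=R_0+O(1)$. So for each ray there is at most one $i$ such that $(p|b_i^{-1}o)_o>R+R_1+2\delta$ for some $p$ on the ray. There is also at most one $i$ with $(y|b_io)_o>R+\delta$. For a remaining $i$ and all $p\in u$ we have
  \[
  (b_ip|b_io)_o=d(o,b_io)-(p|b_i^{-1}o)_o>R+2\delta ,
  \]
  and \eqref{turn} follows.

  Assume for now that $C=Y^\rho$ is not all of $X$. Pick $y\in Y$, a point $z$ with $d(z,Y)=\rho/2$, and $g_0 \in G$ with $d(g_0o,z)\le R_0$. Let $u=x_0\langle w\rangle$, where $d(x_0o_w,o)\le R_0$. Let $\calO$ be a fixed compact neighbourhood of $1$ in $G$ which moves $o$ by at most $1$. For $g\in g_0\calO$, the claim applied to $g^{-1}y$ gives $i$ such that $(y|p)_{go}\le R+2\delta$ for all $p\in gb_iu$. For any $y'\in Y$ we have $(y|y')_{go}\ge\rho/3$ by quasiconvexity. So $(y'|p)_{go}\le R+3\delta$, and
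  \[
  d(p,y')\ge d(go,y')-R-3\delta>2\eta .
  \]
  Hence $gb_iu$ misses $E$ and does not conflict with $\omega$. Its point $gb_ix_0o_w$ is at distance less than $\rho/2$ from $z$, so lies in $C$. Thus $gb_iu$ is fresh.

  For some $i$, the $g\in g_0\calO$ such that $gb_iu$ is fresh have at least a quarter of the measure of $\calO$. Let $\Theta$ consist of the corresponding elements $gb_ix_0$; it has the same measure by unimodularity. Suppose that $x,x'\in\Theta$ and $x'=kxw^n$ with $k\in\langle\omega\rangle$. Then $xo_w$ and $xw^no_w=k^{-1}x'o_w$ both lie in $C$, so $n=0$ by freshness. Now $k$ moves $xo_w$ by at most $\rho$, so $k=1$.

  It remains to show that $C\ne X$ throughout an exploration. This is true for the bounded set $C_0$. Suppose that it holds for $C$, and use the notation of Proposition \ref{pingpong} and its proof. There is a fresh site, so $d(\cdot,C)$ is unbounded by Lemma \ref{local}\eqref{escape}. If $\xi=\emptyset$ then $C'=C^\rho\ne X$. Otherwise take a letter $s$. The ball of radius $\ell/4$ around the midpoint of $\gamma_s$ lies in $U_s\setminus U_s^+$, so by \eqref{block} and \eqref{rest} it meets $Y'$ only along $v_s$. If $C'=X$, the concentric ball of radius $\ell/4-\rho$ lies in $v_s^\rho$. Of any three of its points, one is then within $2\rho+O(1)$ of a geodesic joining the other two. But $X$ has at least three points at infinity, so it contains a triple without this property. By coboundedness so does every ball of radius $\ell/4-\rho$, for large $\ell$.
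\end{proof}


\section{Hard-core processes with signed weights} \label{sec:hardcore}

\subsection{Partition functions}

In this section $P$ is a standard Borel space, $|\nu|$ is a $\sigma$-finite measure on it, and $\nu$ is the product of $|\nu|$ with a Borel function with values $\pm1$. We are given a symmetric and reflexive Borel relation $\sim$ on $P$, called conflict, and a Borel function $a:P\to[0,\infty)$. We write $N(\cdot)$ for the set of elements which conflict with a given element, or with some member of a given set or tuple. The {\em weight} of a Borel set $T$ is $\|T\|=\int_Te^a\,d|\nu|$. We assume the Koteck\'y--Preiss condition \cite{KP}
\begin{equation} \label{KP}
  \|N(\sigma)\|\le a(\sigma)\quad\text{for all }\sigma\in P .
\end{equation}

Let $\chi(\sigma_1,\dots,\sigma_k)$ be $0$ if $\sigma_i\sim\sigma_j$ for some $i\ne j$, and $1$ otherwise. For $T$ of finite weight put
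\[
Z(T)=\sum_{k\ge0}\frac{(-1)^k}{k!}\int_{T^k}\chi\,d\nu^{\otimes k}.
\]
Write $T^*=\bigsqcup_{k\ge1}T^k$. Let $\Phi$ be the signed measure on $P^*$ whose density on $P^k$ with respect to $\nu^{\otimes k}$ is $\frac{(-1)^k}{k!}\sum_{\mathcal G}(-1)^{e(\mathcal G)}$. Here $\mathcal G$ runs over the connected graphs on $\{1,\dots,k\}$ all of whose edges $ij$ satisfy $\sigma_i\sim\sigma_j$, and $e(\mathcal G)$ is the number of edges. The convergence theorem for the cluster expansion \cite[Theorem 1]{Ueltschi}, applied to the measure $-\nu$, gives for all $T$ of finite weight
\begin{equation} \label{cluster}
  Z(T)=\exp\Phi(T^*),\qquad |\Phi|\big(P^*\setminus(P\setminus T)^*\big)\le\|T\| .
\end{equation}
(It is stated there for spaces of finite weight. The inequality is obtained by integrating over $T$ the bound given there for clusters through a point, and it extends to $P$ by monotone convergence.)

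This lets us define ratios of partition functions for sets of infinite weight. Whenever the symmetric difference $S\triangle S'$ has finite weight, let
\[
Z(S':S)=\exp\int\big(1_{(S')^*}-1_{S^*}\big)\,d\Phi .
\]
This positive number equals $Z(S')/Z(S)$ if both sets have finite weight. We have
\[
Z(S'':S)=Z(S'':S')\,Z(S':S),\qquad |\log Z(S':S)|\le\|S\triangle S'\| .
\]
By dominated convergence, $Z(S_n':S_n)\to Z(S':S)$ if $S_n\to S$ and $S_n'\to S'$ pointwise and all $S_n\triangle S_n'$ lie in a fixed set of finite weight. We refer to this as continuity.

\subsection{Shearer's process}

The law in the next lemma can be thought of as Shearer's process on $S\cup V$, conditioned to have no point in $S$. It makes sense although $\nu$ is not positive on $S$.

\begin{lem} \label{shearer}
  Let $S,V\subset P$ be disjoint Borel sets with $\nu\ge0$ on $V$. There is a unique law $\PP_{S,V}$ for a random subset $\xi\subset V$ without conflicts such that, for every $U\subset V$ of finite weight, $\xi\cap U$ is finite and has density
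  \begin{equation} \label{density}
    \chi(\mathbf v)\,Z\big((S\cup U)\setminus N(\mathbf v):S\big),\qquad\mathbf v\in U^k,
  \end{equation}
  with respect to $\sum_{k\ge0}\nu^{\otimes k}/k!$. It depends only on the restrictions of $\nu$ and $\sim$ to $S\cup V$, and has the following properties.
  \begin{enumerate}
  \item \label{markov} Let $V=V_1\sqcup V_2$ and $\xi_i=\xi\cap V_i$. Then $\xi_1$ has law $\PP_{S,V_1}$. Given $\xi_1$, the law of $\xi_2$ is $\PP_{S_1,V_2\setminus N(\xi_1)}$, where $S_1=(S\cup V_1)\setminus N(\xi_1)$.
  \item \label{cancel} Let $S=S_0\sqcup T^-\sqcup T^+$. Suppose that a Borel bijection $\iota:T^-\to T^+$ takes $\nu$ to $-\nu$, and that $\sigma$ and $\iota(\sigma)$ always conflict with the same elements of $S\cup V$. Then $\PP_{S,V}=\PP_{S_0,V}$.
  \item \label{void} If $U\subset V$ has finite weight, the probability that $\xi\cap U=\emptyset$ is at most $(1+\int_Ue^{-a}\,d\nu)^{-1}$.
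  \end{enumerate}
\end{lem}

\begin{proof}
  We first check that \eqref{density} has total mass $1$. If $S$ has finite weight, then $Z(S)$ times this mass is
  \[
  \sum_{k,i,j\ge0}\frac{(-1)^{i+j}}{k!\,i!\,j!}\int_{U^{k+i}\times S^j}\chi\,d\nu^{\otimes(k+i+j)} .
  \]
  By the binomial theorem only the terms with $k+i=0$ survive, and their sum is $Z(S)$. In general we exhaust $S$ by sets of finite weight and use continuity. The passage to the limit is justified because \eqref{density} is bounded by the integrable function $\exp(\|U\|+\sum_ia(v_i))$.

  Let $U=U_1\sqcup U_2$, split $\mathbf v$ accordingly into $\mathbf v_1,\mathbf v_2$, and put $S_1=(S\cup U_1)\setminus N(\mathbf v_1)$ and $U_2'=U_2\setminus N(\mathbf v_1)$. Then \eqref{density} vanishes unless the entries of $\mathbf v_2$ lie in $U_2'$, in which case it equals
  \[
  \chi(\mathbf v_1)\,Z(S_1:S)\cdot\chi(\mathbf v_2)\,Z\big((S_1\cup U_2')\setminus N(\mathbf v_2):S_1\big).
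  \]
  This proves \eqref{markov} for sets of finite weight. In particular the laws \eqref{density} are consistent, and Kolmogorov's theorem gives $\PP_{S,V}$ and the first half of \eqref{markov}.

  For the second half, let $U_n$ be sets of finite weight increasing to $V_1$, and let $U\subset V_2$ have finite weight. Given $\xi\cap U_n$, the law of $\xi\cap U$ is the one associated with the pair of sets $(S\cup U_n)\setminus N(\xi\cap U_n)$ and $U\setminus N(\xi\cap U_n)$. These converge pointwise to $S_1$ and $U\setminus N(\xi_1)$. So the densities converge, and we conclude by the martingale convergence theorem.

  For \eqref{cancel}, suppose first that $S$ has finite weight. In the integrals defining $Z(S)$ and $Z((S\cup U)\setminus N(\mathbf v))$, the contributions of $T^-$ and $T^+$ to each variable cancel, so both sets can be deleted. In general, exhaust $S$ by sets of finite weight which contain $\sigma \in T^-$ exactly when they contain $\iota(\sigma)$, and use continuity.

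  Finally, let $p=Z(S\cup U:S)$ be the probability that $\xi\cap U$ is empty. The probability that it is a single point is
  \[
  p\int_UZ\big((S\cup U)\setminus N(v):S\cup U\big)\,d\nu(v)\ge p\int_Ue^{-a}\,d\nu .
  \]
  The two probabilities add up to at most $1$, which gives \eqref{void}.
\end{proof}


\section{Random rotating families} \label{sec:random}

\subsection{Construction}

We return to the setting of Section \ref{sec:geom}. A {\em segment} of type $w$ is a triple $(x,w,i)\in P=G\times W\times\{1,2\}$, which we view as the arc $xA_w|_{[0,i\ell_w]}$ of the site $x\langle w\rangle$. It is {\em short} if $i=1$ and {\em long} if $i=2$. Thus each site is cut into short segments, and the long segments are the unions of two consecutive ones.

Given numbers $\lambda_w>0$, let $\nu$ be $\lambda_w$ times Haar measure on long segments of type $w$, and $-\lambda_w$ times Haar measure on short ones. For a discrete subgroup $K<G$, the quotient $P_K=K\bs P$ inherits a signed measure, by restricting $\nu$ to a fundamental domain. Two elements of $P_K$ conflict if they have conflicting representatives.

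\begin{lem}
  There are $\lambda_w>0$ and $a_w>0$ such that \eqref{KP} holds on every $P_K$, with $a=a_w$ on segments of type $w$.
\end{lem}

\begin{proof}
  For two segments $\sigma,\beta$, the set of $x\in G$ with $x\beta\sim\sigma$ has finite measure. For a proper action this is because it is relatively compact. For an acylindrical action, choose finite $1$-dense subsets of $\beta$ and $\sigma$. Such an $x$ sends two points of the first, at distance at least $\theta-2\eta-2$ from each other, within $2\eta+2$ of two points of the second. As $\theta\gg\eta$, acylindricity leaves finitely many $x$ for each choice of the four points.

  By left invariance there is thus a finite bound $M(w,w')$ for the Haar measure of the segments of type $w'$ which conflict with a given segment of type $w$. Enumerate $W$, and set $a_{w_n}=1+\max_{i,j\le n}M(w_i,w_j)$, so that $M(w,w')\le a_wa_{w'}$. Any $\lambda_w$ with $\sum_w\lambda_wa_we^{a_w}\le1$ then gives \eqref{KP} on $P$. It holds on $P_K$ too, because $N(K\sigma)$ is the image of $N(\sigma)$.
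\end{proof}

We fix these numbers from now on. Two segments of the same site differ by right multiplication by a power of $w$, and possibly in the value of $i$. Since $G$ is unimodular, this has the following consequence.
\begin{itemize}
\item[(U)] Consider a $K$-equivariant Borel bijection between two $K$-invariant sets of segments which sends each segment to a segment of the same site. The induced map on $P_K$ preserves $|\nu|$.
\end{itemize}
The next lemma is the reason for our choice of signs.

\begin{lem} \label{pairing}
  Let $(\omega,E,C)$ be a windmill with group $K$. The set of fresh segments has a $K$-invariant Borel partition into:
  \begin{itemize}
  \item one long segment $\widehat v\supset v|_{J_v}$ for each fresh site $v$;
  \item pairs formed by a short and a long segment of the same site $v$ (which need not be fresh), with the same restriction to $J_v$.
  \end{itemize}
\end{lem}

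\begin{proof}
  Let $v$ be a site meeting $C$. By Lemma \ref{local}\eqref{trace}, whether an arc of $v$ is fresh depends only on its restriction to $J_v$. Let $\Pi_n=[n\ell_w,(n+1)\ell_w]$, and let those meeting $J_v$ be the $\Pi_n$ with $j\le n\le k$, where $j$ and $k$ may be infinite. For $j<n<k$ we have $\Pi_n\subset J_v$. By Lemma \ref{local}\eqref{escape}, such a $\Pi_n$ contains an interval of length $\ell_w-4c\ge D$ which is mapped into $C$. By (W2) no fresh arc contains it.

  If $j$ is finite, pair $\Pi_j$ with $\Pi_{j-1}\cup\Pi_j$. If $k$ is finite and $k>j$, pair $\Pi_k$ with $\Pi_k\cup\Pi_{k+1}$. The members of a pair have the same restriction to $J_v$, so both are fresh or neither is, and we keep the fresh pairs. If $k>j+1$, then no other segment of $v$ is fresh and $v$ is not fresh. If $k\le j+1$, the only other segment meeting $J_v$ is $\widehat v=\Pi_j\cup\Pi_{j+1}$. It contains $J_v$, so it is fresh exactly when $v$ is.
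\end{proof}

Let $(\omega,E,C)$ be a windmill with group $K$, and let $L$ be a $K$-invariant open set with $E\subset L\subset C$. Consider the following subsets of $P_K$:
\begin{equation} \label{SV}
  \begin{aligned}
    S&=K\bs\{\text{segments which meet $E$ and do not conflict with $\omega$}\},\\
    V_L&=K\bs\{\widehat v: v\text{ is a fresh site meeting }L\}.
  \end{aligned}
\end{equation}
Identifying $\widehat v$ with $v$, we regard $\PP_{S,V_L}$ as the law of a random $K$-invariant set of sites, and we denote it by
\[
\PP(\omega,E,L).
\]
By Lemma \ref{local}\eqref{trace}, $v$ and $\widehat v$ conflict with the same arcs among those meeting $C$. Together with \eqref{noself}, this shows that the random set is admissible. It also shows that the conflicts within $S\cup V_L$ do not depend on which long segment represents a site, provided that it contains $v|_{J_v}$. By (U), neither does the measure. Hence the law does not depend on $C$.

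Now fix a seed $Y_0$. Start from the windmill $(\emptyset,\emptyset,Y_0^\rho)$, and at each step choose $\xi_n$ according to $\PP(\omega_n,E_n,C_n)$. By Lemma \ref{exploration} this is the exploration of a random configuration, whose law we call $\mu_{Y_0}$.

There is no difficulty with measurability. Conflict is an open and reflexive relation on the space of sites, so configurations are locally finite subsets of that space. They form a standard Borel space, and their sites can be enumerated by Borel functions. The sets used above are defined from such an enumeration by countably many open or closed conditions. A fundamental domain depending measurably on $K$ is $\bigcup_i\big(\calO_i\setminus K(\calO_1\cup\dots\cup\calO_{i-1})\big)$, where the $\calO_i$ form an open cover of $G$ with $\diam(\calO_io)<1$.

\subsection{Invariance}

We first show that a step of the construction can be made in two stages, with the group being enlarged in between.

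\begin{lem} \label{twostage}
  Let $(\omega,E,C)$ and $L$ be as above, and let $\xi$ have law $\PP(\omega,E,C)$. Let $\xi^1$ be the set of sites of $\xi$ which meet $L$, and $\xi^2=\xi\setminus\xi^1$. Let $\omega'$ be the configuration generated by $\omega\cup\xi^1$, and $K'$ its group. Assume that $(\omega',K'L,C'')$ is a windmill for some $C''\supset K'C$.

  Then $\xi^1$ has law $\PP(\omega,E,L)$, and given $\xi^1$ the set $K'\xi^2$ has law $\PP(\omega',K'L,K'C)$.
\end{lem}

\begin{proof}
  Use the notation \eqref{SV}. By Lemma \ref{shearer}\eqref{markov} the first assertion holds, and the conditional law of $\xi^2$ is $\PP_{S_1,V'}$, where
  \[
  S_1=(S\cup V_L)\setminus N(\xi^1),\qquad V'=(V_C\setminus V_L)\setminus N(\xi^1).
  \]
  Let $\calA$ be the set of arcs which meet $C$ and do not conflict with $\omega\cup\xi^1$. Then $V'$ represents the $K$-orbits of sites in $\calA$ which miss $L$.

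  Let $S'$ be the set of $K$-orbits of segments in $\calA$ which meet $L$. Such a segment either meets $E$ or is fresh. Whether a fresh segment of a site $v$ meets $L$, and which arcs meeting $C$ it conflicts with, depend only on its restriction to $J_v$. So $S'\setminus S_1$ is a union of pairs from Lemma \ref{pairing}, and the two members of a pair conflict with the same elements of $S'\cup V'$. By (U) the pairing takes $\nu$ to $-\nu$. Lemma \ref{shearer}\eqref{cancel} now gives $\PP_{S_1,V'}=\PP_{S',V'}$.

  It remains to pass from $K$ to $K'=F\rtimes K$, where $F=\langle\xi^1\rangle$. Let $\calA'$ be the set of arcs which meet $K'C$ and do not conflict with $\omega'$. We apply Proposition \ref{pingpong}\eqref{apart} to the admissible set $\xi^1$. It shows that $\calA'$ is the disjoint union of the $g\calA$, $g\in F$, that there are no conflicts between different parts, and that an arc in $\calA$ meets $K'L=FL$ only if it meets $L$. So $K\bs\calA\to K'\bs\calA'$ is a bijection preserving conflicts. It preserves measures, since a fundamental domain for $K$ in $\calA$ is one for $K'$ in $\calA'$. Finally, it takes $S'$ and $V'$ to the sets of segments and sites which define $\PP(\omega',K'L,K'C)$.
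\end{proof}

\begin{prop} \label{invariance}
  The law $\mu_{Y_0}$ does not depend on the seed $Y_0$, and it is $G$-invariant.
\end{prop}

\begin{proof}
  The construction is equivariant, that is $g_*\mu_{Y_0}=\mu_{gY_0}$, so it suffices to prove the first assertion. Since $X$ is geodesic, any two seeds are joined by a finite chain of seeds in which consecutive terms are nested. So we need only compare two seeds $Y_0\subset Y_0'$.

  Let $\omega$ be any configuration, and let $C_n$ and $C_n'$ be the sets in its explorations from $Y_0$ and $Y_0'$. Put $L_{2n}=C_n$ and $L_{2n+1}=C_n'$, and $L_{-2}=L_{-1}=\emptyset$. We have $L_0\subset L_1\subset L_0^\rho\subset L_2$, and $L_{j+2}=\Psi_\omega(L_j)$ for $j\ge0$. As $\Psi_\omega$ is increasing, the two explorations interlace:
  \[
  L_0\subset L_1\subset L_2\subset L_3\subset\cdots
  \]
  Let $\zeta_j=\omega[L_j]$ and $H_j=\langle\zeta_j\rangle$. Then $\zeta_j$ determines the $\zeta_i$ for $i\le j$ and the $L_i$ for $i\le j+2$. By Lemma \ref{exploration}, for all $j\ge0$ the triple
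  \[
  \calW_j=(\zeta_{j-2},\,H_{j-2}L_{j-2},\,L_j)
  \]
  is a windmill. The even ones form the exploration from $Y_0$, and the odd ones that from $Y_0'$.

  For $j\ge0$ let $\mathcal T_j$ be the following random transition from $\zeta_{j-1}$ to $\zeta_j$. Draw a set of sites according to
  \[
  \PP(\zeta_{j-1},\,H_{j-1}L_{j-1},\,H_{j-1}L_j),
  \]
  and take the configuration which it generates together with $\zeta_{j-1}$. This law is defined because $\calW_{j+1}$ is a windmill and $H_{j-1}L_j\subset L_{j+1}$. Let $\mathcal T_{-1}$ be the trivial transition.

  Apply Lemma \ref{twostage} to $\calW_j$ with $L=H_{j-2}L_{j-1}$. Here $\xi^1$ is the set of sites of $\zeta_{j-1}\setminus\zeta_{j-2}$ which meet $L$, and $\omega'=\zeta_{j-1}$. So conditioning on $\zeta_{j-2}$ and $\xi^1$ is the same as conditioning on $\zeta_{j-1}$. The hypothesis of the lemma holds with $C''=L_{j+1}$. Its conclusion is that the step of our construction at $\calW_j$, which leads from $\zeta_{j-2}$ to $\zeta_j$, consists of $\mathcal T_{j-1}$ followed by $\mathcal T_j$.

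  We use this for even $j$ if $\omega$ has law $\mu_{Y_0}$, and for odd $j$ if it has law $\mu_{Y_0'}$. In both cases $(\zeta_j)$ is the Markov chain with transitions $\mathcal T_0,\mathcal T_1,\dots$ started at $\zeta_{-1}=\emptyset$. Since $\omega=\bigcup_j\zeta_j$, the two laws agree.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Fix a seed, and let $\omega$ have the invariant law $\mu$ of Proposition \ref{invariance}. Let $w\in W$. By Lemma \ref{room} and (U), at each step the orbits of fresh sites of type $w$ include a set of finite weight and of $\nu$-measure at least $\lambda_wm_0$. By Lemma \ref{shearer}\eqref{void}, the conditional probability given $\omega_n$ that $\xi_n$ has no site of type $w$ is at most
\[
(1+\lambda_wm_0e^{-a_w})^{-1}<1 .
\]
So almost surely every type occurs in infinitely many $\xi_n$. This Borel event also has probability $1$ for almost every ergodic component of $\mu$ (see \cite{Varadarajan} for the ergodic decomposition). Take such a component and push it forward by the equivariant Borel map $\omega\mapsto\langle\omega\rangle$. By the description of $\langle\omega\rangle$ following Lemma \ref{exploration}, the resulting ergodic IRS has the required properties. \qed


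\section{Non-induced IRSs in Lie groups of rank one} \label{sec:lie}

We prove Theorem \ref{lie}. The group $G$ is unimodular and acts properly and transitively on its symmetric space $X$, so Theorem \ref{main} applies.

\subsection{Subgroups of lattices}

Choose $W$ so that $\tau(W)$ is dense in $[\ell,\infty)$, and let $H$ be the resulting IRS. Almost surely, a subgroup of finite index $m$ in $H$ contains elements of length $m!\,\tau(w)$ for all $w\in W$. On the other hand a lattice has only finitely many translation lengths below any bound, because all closed geodesics in its quotient meet a fixed compact set. So no finite-index subgroup of $H$ lies in a lattice.

For any $t\ge\ell$ we may add to $W$ an element of length $t$, and then $t\in\tau(H)$ almost surely. A given random countable subset of $\RR$ contains only countably many numbers with positive probability. Hence we obtain continuum many distinct IRSs.

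\subsection{Limits of subgroups of lattices}

Suppose that $G$ is locally isomorphic to $\Sp(n,1)$, $n\ge2$, or to $F_4^{-20}$. All its lattices are then arithmetic \cite{Corlette,GS}. We use the arithmetic Margulis lemma of Fr\k{a}czyk, Hurtado and Raimbault \cite{FHR}: there is $\eps_G>0$ such that, in an arithmetic lattice with trace field $k$, the elements moving a given point of $X$ by at most $\eps_G[k:\mathbb Q]$ generate a virtually nilpotent group.

Add to $W$ an element $w$ such that the spectral radius of $\Ad(w)$ is transcendental. Almost surely $H$ contains a conjugate $g$ of $w$, and a loxodromic element $h$ with no fixed point in common with $g$. Suppose that $H$ is a Chabauty limit of subgroups of lattices $\Gamma_i$. Then there are $g_i,h_i\in\Gamma_i$ with $g_i\to g$ and $h_i\to h$. For large $i$ these generate a non-elementary group, so the trace fields $k_i$ of the $\Gamma_i$ have bounded degree.

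The characteristic polynomial of $\Ad(g_i)$ has coefficients in the ring of integers of $k_i$. Its images under the other embeddings of $k_i$ have all their roots on the unit circle. The eigenvalues of the $\Ad(g_i)$ are therefore algebraic integers of bounded degree with bounded conjugates, and there are only finitely many such numbers. So the eigenvalues of $\Ad(g)$ are algebraic, a contradiction. \qed


\section{Faithful and spanning IRSs in acylindrically hyperbolic groups} \label{sec:discrete}

We prove Theorem \ref{discrete}. By \cite[Theorems 1.1 and 1.2]{Osin}, the group $\Gamma$ has a hyperbolic Cayley graph $X$ on which its action is acylindrical and non-elementary. If $\Gamma$ is hyperbolic we use a finite generating set. Let $H$ be the IRS given by Theorem \ref{main} for
\[
W=\{w\in\Gamma:\tau(w)\ge\ell\}.
\]
In a hyperbolic group $W$ omits only finitely many conjugacy classes, which gives the second part of the theorem. In general, each $w\in W$ almost surely has a conjugate in $H$. As $\Gamma$ is countable and the law of $H$ is invariant, $w\in H$ with positive probability.

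\subsection{Spanning}

Let $g\in\Gamma$. The pairs $(b^+,b^-)$ of attracting and repelling points of loxodromic elements $b$ are dense in the square of the limit set, so we can choose $b$ with $gb^+\ne b^-$. Then $(gb^no|b^{-n}g^{-1}o)_o$ stays bounded as $n\to+\infty$, and so $\tau(gb^n)\to\infty$. Thus
\begin{equation} \label{long}
  gb^n\in W\quad\text{and}\quad b^n\in W\quad\text{for all large }n .
\end{equation}
Hence $W$ generates $\Gamma$, and $H$ is spanning.

\subsection{Faithfulness}

Suppose that $g\ne1$ lies in $H$ almost surely. Then so do all its conjugates. Moreover $\tau(g)\ge\ell/2$, so $g^2\in W$, and almost surely some conjugate $xg^2x^{-1}$ belongs to a basis of $H$. This element is the square of $xgx^{-1}\in H$, which is impossible for a member of a basis of a free group.

\subsection{Weak mixing}

Let $\mathcal H$ be a finite-dimensional invariant subspace of $L^2(\sub_\Gamma)$, where $\sub_\Gamma$ is the space of subgroups with the law of $H$. We must show that $\mathcal H$ consists of constants. Let $\Lambda$ be the closure of the image of $\Gamma$ in the unitary group of the dual space $\mathcal H^*$. Evaluation of functions gives an equivariant map $\sub_\Gamma\to\mathcal H^*$. By ergodicity it sends the law of $H$ to the invariant measure on a single $\Lambda$-orbit $M$, which is a compact Riemannian manifold.

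An element $w\in W$ normalises $H$ with positive probability, so it fixes a subset of $M$ of positive measure. Being an isometry, it is the identity on some connected component of $M$. In \eqref{long} we can choose $n$ so that $b^n$ is arbitrarily near the identity of $\Lambda$, so the image of $W$ is dense in $\Lambda$. Hence every element of $\Lambda$ is the identity on some component of $M$.

A group acting transitively on a finite set with more than one point has an element without fixed points. So $M$ is connected and $\Lambda$ acts trivially on it. Therefore $M$ is a point, and the functions in $\mathcal H$ are constant. \qed


\end{document}
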